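\documentclass[a4paper,10pt]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,cite}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\m}{\mathfrak m}
\newcommand{\q}{\mathfrak q}
\newcommand{\R}{\mathbb R}
\newcommand{\Area}{\operatorname{Area}}

\title{Existence of constant mean curvature Cauchy surfaces\\ in Lorentzian length spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that constant mean curvature (CMC) Cauchy surfaces exist in non-smooth spacetimes. The setting is that of timelike non-branching Lorentzian length spaces with the synthetic strong energy condition. No differentiable or product structure is assumed. We obtain CMC surfaces between barriers, with prescribed boundary, and through every point that satisfies Bartnik's compactness condition. They are unique when the mean curvature is not zero. As a consequence, a timelike complete, spatially compact space whose future causal boundary is one point splits topologically and measurably along timelike lines. The method also gives a new result for smooth spacetimes: under the strong energy condition, Cauchy surfaces of non-zero constant mean curvature persist under $C^0$ perturbations of the metric.
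\end{abstract}

\section{Introduction}

Synthetic Lorentzian geometry studies spacetimes through their time separation and their volume alone. The Lorentzian length spaces of Kunzinger and S\"amann \cite{KS} carry bounds on timelike sectional curvature and admit a splitting theorem \cite{BORS}. After McCann \cite{McC} and Mondino and Suhr \cite{MS} characterized the strong energy condition (SEC) by optimal transport, Cavalletti and Mondino \cite{CM1} introduced timelike Ricci bounds for these spaces and extended Hawking's singularity theorem to them.

A natural test for the theory is the \emph{Bartnik Splitting Conjecture} (BSC) \cite{Bart88}.

\medskip
\noindent\textbf{Conjecture.} A timelike geodesically complete spacetime that has compact Cauchy surfaces and obeys the SEC is a product $(\Sigma\times\R,h-dt^2)$.
\medskip

\noindent A proof was announced in \cite{MO}, but later work treats the conjecture as open \cite{Min,Oha,GLO}; see also \cite{Tak} and the survey \cite{GalS}. The classical route to it goes through CMC Cauchy surfaces. These exist between barriers \cite{Ger,Bart84}. They also exist through any point $p$ for which the complement of $I^+(p)\cup I^-(p)$ is compact \cite{Bart88}, and hence in the absence of observer horizons \cite{Gal84,Tip}. A complete spacetime with the SEC that contains one must split. CMC surfaces also provide the standard time function of mathematical cosmology \cite{MT}. All these existence results rest on gradient estimates for a quasilinear elliptic equation.

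Flores, Herrera and Solis \cite{FHS} obtained a synthetic version of the BSC. They assume a topological product $\Sigma\times\R$ and a sectional curvature bound, show that the future causal boundary is one point, and apply \cite{BORS}. They point out that the CMC route was closed to them, since Lorentzian length spaces had no theory of such surfaces. One-sided mean curvature bounds do appear as hypotheses in \cite{CM1}, in the spirit of \cite{Ket}. To our knowledge, however, no existence theorem for CMC surfaces was available.

In this work we supply that theory, under the SEC in place of a sectional bound. We work with \emph{SEC spaces} (Definition \ref{def:sec}). These are regular, globally hyperbolic, timelike non-branching Lorentzian length spaces with a measure $\m$ satisfying $\mathsf{TCD}^e_p(0,N)$. Our Cauchy surfaces are compact by definition. We say that a Cauchy surface has $H\le c$ if volume grows at exponential rate at most $c$ along the geodesics that maximize the distance from it to the future. The bound $H\geq c$ is defined in the same way from the past, and $H=c$ means that both hold. We write $I(B)=I^+(B)\cup I^-(B)$ and $n=N-1$.

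\begin{theorem}\label{thm:main}
Let $X$ be an SEC space and let $c\in\R$.
\begin{enumerate}[label=(\roman*)]
\item If $X$ has a Cauchy surface with $H\le c$ and one with $H\ge c$, then there is a Cauchy surface with $H=c$ between them.
\item If $B\neq\emptyset$ is compact and achronal and $X\setminus I(B)$ is compact, then some Cauchy surface contains $B$ and has $H=c$ away from $B$.
\item If $X\setminus I(p)$ is compact, then a CMC Cauchy surface passes through $p$. If $X$ has a Cauchy surface $S$ and its future causal boundary is one point, this applies to every $p\in J^+(S)$ outside a compact set.
\end{enumerate}
For $c\ne0$, the surfaces in (i) and (ii) are unique.
\end{theorem}

Part (ii) solves the Plateau problem, treated in the smooth case in \cite{BS,BartActa}. For expanding spaces we obtain a canonical time parameter. The next statement extends the existence theorem of Galloway and Ling \cite{GL} and the monotonicity of the reduced volume of Fischer and Moncrief \cite{FM}.

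\begin{theorem}\label{thm:expanding}
Let $X$ be a future timelike complete SEC space having a Cauchy surface with $H\geq c_0>0$. Then for each $c\in(0,c_0]$ there is exactly one Cauchy surface $\Sigma(c)$ with $H=c$. These surfaces depend continuously on $c$, move to the future as $c$ decreases, and fill the region between any two of them. Moreover, for $c<c'$,
\[
\tau(\Sigma(c'),\Sigma(c))\le \frac nc-\frac n{c'},\qquad c^{n}\Area\Sigma(c)\le (c')^{n}\Area\Sigma(c')<\infty .
\]
\end{theorem}

The CMC route to the BSC can now be followed in the synthetic setting.

\begin{theorem}\label{thm:split}
Let $X$ be a timelike complete SEC space with a Cauchy surface $\Sigma$ that has $H\le 0$ or $H\geq0$. Then $\Sigma$ has $H=0$, and there is a homeomorphism $f:\Sigma\times\R\to X$ such that the curves $f(y,\cdot)$ are unit speed timelike lines, $t$ is the signed distance from $\Sigma$, and $\m=f_\#(\mu\otimes dt)$ for a finite measure $\mu$ on $\Sigma$.

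Such a $\Sigma$ exists if $X\setminus I(p)$ is compact for one point $p$. In particular, it exists if $X$ has a Cauchy surface and its future causal boundary is one point.
\end{theorem}

A metric product cannot be expected in this generality, because flat Lorentz--Finsler cylinders satisfy the hypotheses \cite{BO}. Under the assumptions of \cite{BORS}, any of the lines yields one.

Our last result shows that the definition of CMC is the right one, and that the method has consequences for smooth metrics. Classical barriers persist only under $C^1$ perturbations.

\begin{theorem}\label{thm:smooth}
Let $(M,g)$ be a smooth, connected, globally hyperbolic spacetime obeying the SEC.
\begin{enumerate}[label=(\roman*)]
\item A compact Cauchy surface has $H=c$ in our sense if and only if it is smooth, spacelike and of constant mean curvature $c$.
\item Let $\Sigma$ be such a surface with $c\neq0$. Let $g_j$ be smooth metrics on a fixed neighbourhood of $\Sigma$ that obey the SEC and converge to $g$ in $C^0$. Then, for large $j$, the metric $g_j$ has a smooth spacelike hypersurface $\Sigma_j$ of constant mean curvature $c$. The $\Sigma_j$ are graphs over $\Sigma$ and converge to it uniformly.
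\end{enumerate}
\end{theorem}

We do not prove the BSC itself. As in Bartnik's smooth theorem, Theorem \ref{thm:split} keeps an additional hypothesis. Nor do we claim that, in non-smooth spaces, the surfaces $\Sigma(c)$ are acausal or pairwise disjoint.

The proofs use no elliptic theory. We replace the area of a surface by the volume of a slab of timelike thickness $r$, and we maximize a weighted version of this volume. The main point is that the two faces of a maximizing slab satisfy \emph{exact} mean curvature bounds, which survive as $r\to0$. Related thickened perimeters have been studied in Euclidean space \cite{CDNV}. The closest result in positive signature is the Laplacian comparison for perimeter minimizers in $\mathsf{RCD}$ spaces of Mondino and Semola \cite{MoSe}. Its proof uses the linear theory of those spaces, which is not available here.

Section \ref{sec:prelim} collects the tools and defines mean curvature. Section \ref{sec:slabs} studies maximizing slabs. Theorems \ref{thm:main} and \ref{thm:expanding} are proved in Section \ref{sec:cmc}, Theorem \ref{thm:split} in Section \ref{sec:bsc}, and Theorem \ref{thm:smooth} in Section \ref{sec:smooth}.

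\section{Preliminaries}\label{sec:prelim}

Every statement below has a time dual, which we use without further comment.

\subsection{Lorentzian length spaces and their Cauchy surfaces}

Let $(X,d,\ll,\le,\tau)$ be a regularly localisable, globally hyperbolic Lorentzian length space with proper metric $d$. We use the following standard facts \cite{KS,BORS}.
\begin{enumerate}[label=(F\arabic*)]
\item The function $\tau$ is finite and continuous, the relation $\le$ is closed, and $J^+(C)\cap J^-(C')$ is compact for compact $C,C'$.
\item Every point is an endpoint of a future and of a past timelike curve. In particular $J^\pm(x)=\overline{I^\pm(x)}$. These sets are never compact, since $\tau(x,\cdot)$ and $\tau(\cdot,x)$ have no maximum on them.
\item Distinct causally related points are joined by a distance realizer. A realizer of positive length is timelike, and we parametrize it by $\tau$-length.
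\item Consider future causal curves that start in a compact set and end at a divergent sequence of points. A subsequence converges to a future inextendible causal curve. This curve leaves every compact set and contains all accumulation points of the subsequence.
\end{enumerate}
The space is \emph{timelike non-branching} if two timelike realizers that are defined on the same interval and agree on a non-degenerate subinterval coincide. It is \emph{future timelike complete} if every future inextendible timelike realizer has infinite length, and \emph{timelike complete} if the dual condition holds as well.

For compact sets $V,V'$ we put
\[
\tau_V(x)=\max_{y\in V}\tau(y,x),\qquad \tau^V(x)=\max_{y\in V}\tau(x,y),\qquad \tau(V,V')=\max_{V'}\tau_V ,
\]
with $\tau_\emptyset=0$. These functions are continuous, and $\tau_V(z)\ge\tau_V(x)+\tau(x,z)$ whenever $x\in J^+(V)$ and $x\le z$.

\begin{definition}
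A \emph{Cauchy surface} is a compact achronal set $\Sigma$ with $X=I^-(\Sigma)\cup\Sigma\cup I^+(\Sigma)$.
\end{definition}

The union is disjoint and $J^\pm(\Sigma)=X\setminus I^\mp(\Sigma)$. By (F1) and non-imprisonment, every inextendible causal curve meets $\Sigma$. In a smooth spacetime these sets are the compact topological Cauchy hypersurfaces. We write $S\preceq T$ if $J^-(S)\subset J^-(T)$, or equivalently if $\tau(T,S)=0$.

\begin{lemma}\label{lem:cauchy}
\begin{enumerate}[label=(\alph*)]
\item Let $C\ne\emptyset$ be compact. Assume that $C$ contains a Cauchy surface, or that $C$ is achronal and $X\setminus I(C)$ is compact. Then $\partial J^-(C)=J^-(C)\setminus I^-(C)$ is a Cauchy surface with causal past $J^-(C)$.
\item Let $\Sigma$ be a Cauchy surface and $C_s=J^+(\Sigma)\cap\{\tau_\Sigma\le s\}$. For small $s>0$, the set $C_s$ is compact and lies in any given neighbourhood of $\Sigma$. Whenever $s>0$ and $C_s$ is compact, $\Sigma_s:=\{\tau_\Sigma=s\}$ is a Cauchy surface, and $\tau_\Sigma=s+\tau_{\Sigma_s}$ on $J^+(\Sigma_s)$.
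\item The Cauchy surfaces contained in a compact set form a compact space for the Hausdorff distance. If $S_j\to S$, then $\tau_{S_j}\to\tau_S$ locally uniformly.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $P=J^-(C)$. Its interior is $I^-(C)$ by (F2), so $\partial P$ is achronal. It is compact, since it lies in $J^+(C)\cap J^-(C)$ in the first case and in $X\setminus I(C)$ in the second.

If $x\in I^-(C)$, a point of $C$ that maximizes $\tau(x,\cdot)$ belongs to $\partial P$. Thus $x\in I^-(\partial P)$. If $x\notin P$, then $I^-(x)$ meets $P$. This is clear in the first case. In the second, $I^-(x)$ would otherwise miss $I(C)$, and $J^-(x)$ would be compact. A timelike curve from $P$ to $x$ crosses $\partial P$, so $x\in I^+(\partial P)$.

(b) Let $U$ be a compact neighbourhood of $\Sigma$. On $\partial U\cap J^+(\Sigma)$, the function $\tau_\Sigma$ has a positive lower bound. The same bound holds on $J^+(\Sigma)\setminus U$, because causal curves from $\Sigma$ to this set cross $\partial U$. This proves the first claim. Next, $J^-(C_s)=\{\tau_\Sigma\le s\}$ and $I^-(C_s)=\{\tau_\Sigma<s\}$, so (a) applies. The last identity holds because a realizer from $\Sigma$ to a point of $J^+(\Sigma_s)$ meets $\Sigma_s$.

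(c) Let $S$ be a Hausdorff limit of Cauchy surfaces $S_j$. Continuity of $\tau$ gives the convergence of $\tau_{S_j}$ and shows that $S$ is achronal. Given $x\notin S$, choose a short timelike curve through $x$, from $x'$ to $x''$, that misses $S$. It misses $S_j$ for large $j$, so it lies in $I^+(S_j)$ or in $I^-(S_j)$. In the limit, $x'\in J^+(S)$ or $x''\in J^-(S)$. Hence $x\in I(S)$.
\end{proof}

We call $\Sigma_s$ a \emph{parallel surface}, and we put $\Sigma_{-s}=\{\tau^\Sigma=s\}$. By (a), Cauchy surfaces form a lattice with
\[
S\vee T=\partial J^-(S\cup T),\qquad S\wedge T=\partial J^+(S\cup T).
\]
Here $J^-(S\vee T)=J^-(S)\cup J^-(T)$ and $J^+(S\vee T)=J^+(S)\cap J^+(T)$, and dually for $S\wedge T$.

\subsection{Ricci curvature bounds}

\begin{definition}\label{def:sec}
An \emph{SEC space} is a timelike non-branching space $X$ as above, with a Radon measure $\m$ of full support. We require that $X$ and its time reversal satisfy the condition $\mathsf{TCD}^e_p(0,N)$ of \cite{CM1} for some $p\in(0,1)$ and $N\in(1,\infty)$.
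\end{definition}

A smooth globally hyperbolic spacetime of dimension $N$ obeying the SEC is an example \cite{McC,MS}. The curvature condition enters our proofs only through the following localization theorem of Cavalletti and Mondino \cite{CM1,CM2}; see also \cite{BM}.

\begin{theorem}\label{thm:needles}
Let $V$ be a compact achronal subset of an SEC space. There are a probability space $(Q,\q)$ and measurable families of timelike realizers $\gamma_\alpha:[0,\ell_\alpha)\to X$ and of continuous functions $h_\alpha$ on $[0,\ell_\alpha)$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\gamma_\alpha(0)\in V$ and $\tau_V(\gamma_\alpha(t))=t$, and the sets $\gamma_\alpha((0,\ell_\alpha))$ are pairwise disjoint.
\item $h_\alpha>0$ on $(0,\ell_\alpha)$, and $h_\alpha^{1/n}$ is concave.
\item For every Borel set $Y\subset I^+(V)$,
\begin{equation}\label{eq:dis}
\m(Y)=\int_Q\int_0^{\ell_\alpha}1_Y(\gamma_\alpha(t))\,h_\alpha(t)\,dt\,d\q(\alpha).
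\end{equation}
\end{enumerate}
\end{theorem}

We call the $\gamma_\alpha$ the \emph{future needles} of $V$, and $\gamma_\alpha(0)$ their \emph{feet}. The \emph{past needles} are parametrized by $\tau^V$. Concavity gives
\begin{equation}\label{eq:conc}
h_\alpha(t)\le (t/t')^n\,h_\alpha(t')\quad(0<t'<t<\ell_\alpha),\qquad \max_{[0,a]}h_\alpha\le\frac Na\int_0^ah_\alpha\,dt\quad(0<a<\ell_\alpha).
\end{equation}

Two further consequences will be used often. First, let $z=\gamma_\alpha(t)$ with $0<t<\ell_\alpha$. Then
\begin{equation}\label{eq:nb}
x\in J^+(V),\quad x\le z,\quad \tau_V(x)+\tau(x,z)=t\qquad\Longrightarrow\qquad x=\gamma_\alpha(\tau_V(x)).
\end{equation}
Indeed, a realizer from $x$ to $z$ followed by $\gamma_\alpha$ is again a realizer, so (F3) and non-branching apply.

Second, let $Y\subset\{\tau_V>s\}$ and $Y'$ be Borel sets. Suppose that, for almost every $\alpha$, the condition $\gamma_\alpha(t)\in Y$ implies both $\gamma_\alpha(t-s)\in Y'$ and $h_\alpha(t)\le\Lambda h_\alpha(t-s)$. Then \eqref{eq:dis} gives $\m(Y)\le\Lambda\,\m(Y')$. We refer to this as \emph{sliding} $Y$ into $Y'$.

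\subsection{Mean curvature bounds}

\begin{definition}
Let $\Sigma$ be a Cauchy surface and $B\subset\Sigma$ a compact set. We say that $\Sigma$ has $H\le c$ \emph{away from} $B$ if $e^{-ct}h_\alpha(t)$ is non-increasing for almost every future needle whose foot is not in $B$. It has $H\ge c$ away from $B$ if $e^{ct}h_\alpha(t)$ is non-increasing for almost every such past needle. It has $H=c$ away from $B$ if both conditions hold. We omit $B$ when it is empty.
\end{definition}

Suppose that $\Sigma$ is a smooth spacelike surface in a smooth spacetime. Then $h_\alpha$ is a multiple of the Jacobian of the normal exponential map. Hence $h_\alpha'(0)/h_\alpha(0)$ is the mean curvature for future needles, and its opposite for past ones. Since $\log h_\alpha$ is concave, the definition agrees with the classical one, with $H>0$ meaning expansion.

The next proposition shows that the definition does not depend on the choice of needles.

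\begin{proposition}\label{prop:char}
Let $\Sigma$ be a Cauchy surface, $u=\tau_\Sigma$, $B\subset J^+(\Sigma)$ a compact set and $\rho\ge0$. The following are equivalent.
\begin{enumerate}[label=(\alph*)]
\item For almost every future needle whose foot is not in $B$, the function $e^{-ct}h_\alpha(t)$ is non-increasing for $t>\rho$.
\item For every $s>0$ and every compact $Z\subset\{u>\rho+s\}\cap\{u>\tau_B\}$, we have $\m(Z)\le e^{cs}\m(\sigma_sZ)$, where
\[
\sigma_sZ=\{x:\ \tau(x,z)=s=u(z)-u(x)\text{ for some }z\in Z\}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:nb}, an interior point of a needle satisfies $u>\tau_B$ if and only if the foot is not in $B$. So (a) implies (b), by sliding $Z$ into the compact set $\sigma_sZ$.

Suppose that (a) fails. Then, for some rational $s>0$, there is a set of positive measure of points $\gamma_\alpha(t)$ with $\gamma_\alpha(0)\notin B$, $t>\rho+s$ and $h_\alpha(t)>e^{cs}h_\alpha(t-s)$. Let $Z$ be a compact subset of positive measure. By \eqref{eq:nb}, $\sigma_sZ$ consists exactly of the corresponding points $\gamma_\alpha(t-s)$. Then \eqref{eq:dis} contradicts (b).
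\end{proof}

We denote these conditions by $\mathrm M(c,B,\rho)$. Thus $H\le c$ away from $B$ means $\mathrm M(c,B,0)$.

\begin{corollary}\label{cor:closed}
Let $S_j\to\Sigma$ be Cauchy surfaces satisfying $\mathrm M(c_j,B,\rho_j)$, where $c_j\to c$ and $\rho_j\to0$. Then $\Sigma$ satisfies $\mathrm M(c,B,0)$.
\end{corollary}

\begin{proof}
A compact set $Z$ as in (b) for $\Sigma$ is also as in (b) for $S_j$ when $j$ is large. The corresponding sets $\sigma^j_sZ$ lie in a fixed compact set, and all their accumulation points belong to $\sigma_sZ$. Hence $\limsup\m(\sigma_s^jZ)\le\m(\sigma_sZ)$.
\end{proof}

The usual consequences of the Raychaudhuri equation remain true. Item (b) below is Hawking's theorem, as in \cite{CM1}.

\begin{lemma}\label{lem:ray}
Let $\Sigma$ be a Cauchy surface.
\begin{enumerate}[label=(\alph*)]
\item A parallel surface $\Sigma_s$ has $H\le c$ if and only if $\Sigma$ satisfies $\mathrm M(c,\emptyset,s)$. It always has $H\le n/s$. If $\Sigma$ has $H\le c$ with $c\geq0$, then $\Sigma_s$ has $H\le c/(1+cs/n)$.
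\item If $\Sigma$ has $H\le c$, then $h_\alpha(t)^{1/n}\le h_\alpha(0)^{1/n}(1+ct/n)$ for almost every $\alpha$. If moreover $c<0$, then $\tau_\Sigma\le n/|c|$ on $X$.
\item If $c\neq0$ and $e^{-ct}h_\alpha(t)$ is non-increasing, then it is strictly decreasing.
\end{enumerate}
\end{lemma}

\begin{proof}
The two conditions in the first claim have the same form in Proposition \ref{prop:char}(b). The bound $n/s$ then follows from \eqref{eq:conc}.

If $H\le c$, the concave function $f=h_\alpha^{1/n}$ has $f(0)>0$ and $f'(0^+)\le cf(0)/n$. So $f(t)\le f(0)(1+ct/n)$, and for $c\ge0$ the quotient $f(t)/(1+ct/n)$ is non-increasing. For $c<0$ we get $\ell_\alpha\le n/|c|$, and this bounds $\tau_\Sigma$ because $\m$ has full support. Finally, when $c\neq 0$, a concave function cannot be a positive multiple of $e^{ct/n}$ on an interval.
\end{proof}

\section{Structure of maximizing slabs}\label{sec:slabs}

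Every Cauchy surface $\Sigma$ has measure zero. Indeed, it lies in $I^+(\Sigma_{-s})$ for small $s$, and it meets each needle of $\Sigma_{-s}$ at most once. Fix a reference Cauchy surface $S_*$ and define the signed volume
\[
v(S)=\m\big(J^-(S)\setminus J^-(S_*)\big)-\m\big(J^-(S_*)\setminus J^-(S)\big).
\]
It is finite by (F1). It is continuous for the Hausdorff distance by dominated convergence.

\begin{definition}
Fix $r>0$ and $c\in\R$. A \emph{slab} is a pair $(S,T)$ of Cauchy surfaces with $\tau(S,T)\le r$. Its \emph{weighted volume} is
\[
\Phi(S,T)=e^{-cr}v(T)-v(S).
\]
The slab \emph{spans} a compact set $B$ if $B\subset J^+(S)\cap J^-(T)$. It is \emph{locally maximizing relative to} $B$ if it spans $B$ and maximizes $\Phi$ among the slabs that span $B$ and lie in some neighbourhood of $J^+(S\cup T)\cap J^-(S\cup T)$.
\end{definition}

For a smooth surface, $\Phi(S,S_r)/r$ tends to $\Area S-c\,v(S)$ as $r\to0$. This is the classical functional for CMC surfaces.

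The inequality $\tau\le r$ extends from $S\times T$ to $J^+(S)\times J^-(T)$. It follows that, if $(S,T)$ and $(S',T')$ are slabs, then so are $(S\wedge S',T\wedge T')$ and $(S\vee S',T\vee T')$. Cutting a slab by a barrier in this way does not decrease $\Phi$.

\begin{proposition}\label{prop:barrier}
Let $(S,T)$ be a slab and $\Sigma$ a Cauchy surface, with $r$ so small that $\Sigma_{\pm r}$ are defined.
\begin{enumerate}[label=(\alph*)]
\item If $\Sigma$ has $H\le c$, then $\Phi(S\wedge\Sigma,\,T\wedge\Sigma_r)\ge\Phi(S,T)$.
\item If $\Sigma$ has $H\ge c$, then $\Phi(S\vee\Sigma_{-r},\,T\vee\Sigma)\ge\Phi(S,T)$.
\end{enumerate}
\end{proposition}

\begin{proof}
In (a), the difference of the two sides is $\m(Y')-e^{-cr}\m(Y)$, where
\[
Y=I^-(T)\cap\{\tau_\Sigma>r\},\qquad Y'=I^-(S)\cap I^+(\Sigma).
\]
If $\gamma_\alpha(t)\in Y$, then $x=\gamma_\alpha(t-r)$ has $\tau^T(x)>r$. So $x\notin J^+(S)$, and $x\in Y'$. Sliding gives $\m(Y)\le e^{cr}\m(Y')$.

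Time reversal exchanges $S$ and $T$ and changes the signs of $v$ and $c$. It therefore multiplies $\Phi$ by $e^{cr}$, and (b) is the dual of (a).
\end{proof}

The converse direction, from maximality to a mean curvature bound, is the key result of the paper.

\begin{theorem}\label{thm:key}
Let $(S,T)$ be locally maximizing relative to $B$. Then $T=S_r$, and $S$ satisfies $\mathrm M(c,B,r)$. The dual statements hold as well. In particular, if $B=\emptyset$, then $T$ has $H\le c$ and $S$ has $H\ge c$.
\end{theorem}

\begin{proof}
Put $u=\tau_S$ and $\lambda=e^{-cr}$.

\smallskip
\emph{Step 1: $T=S_r$.} Suppose that $u(y)<r$ for some $y\in T$. Take $z\gg y$ close to $y$ and put $T'=\partial J^-(T\cup\{z\})$. Then $(S,T')$ is a slab spanning $B$, and $T'$ lies in a small neighbourhood of $T$ by Lemma \ref{lem:cauchy}(b). Since $\m$ has full support, $v(T')>v(T)$, which is a contradiction. So $u=r$ on $T$. Hence $J^-(T)=\{u\le r\}$ and $T=S_r$.

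\smallskip
\emph{Step 2: a compact bundle of needles.} Let $\gamma_\alpha$ be the future needles of $S$. We claim that
\begin{equation}\label{eq:goal}
h_\alpha(0)\ge\lambda\,h_\alpha(r)\qquad\text{for almost every $\alpha$ with $\ell_\alpha>r$ and $\gamma_\alpha(0)\notin B$.}
\end{equation}
This suffices, because the concave function $\log h_\alpha$ then has slope at most $c$ beyond $r$.

Suppose that \eqref{eq:goal} fails. Choose a compact set $Z\subset\{u>r\}$ of positive measure, made of interior points of needles that violate the inequality and have their feet outside $B$. Then $u>\tau_B$ on $Z$. Put $a=\min_Zu>r$, and consider the compact set
\[
\Gamma=\{x\in J^+(S):\ x\le z\text{ and }u(x)+\tau(x,z)=u(z)\text{ for some }z\in Z\}.
\]
By \eqref{eq:nb}, $\Gamma$ is a union of initial segments, of length at least $a$, of the needles that meet $Z$. Let $Q_Z$ be the set of these needles, and define
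\[
A(t)=\int_{Q_Z}h_\alpha(t)\,d\q(\alpha),\qquad 0\le t\le a .
\]
Then $\m(\Gamma\cap\{t_1\le u\le t_2\})=\int_{t_1}^{t_2}A\,dt$. By \eqref{eq:conc} and dominated convergence, $A$ is finite and continuous. By the choice of $Z$,
\begin{equation}\label{eq:bad}
A(0)<\lambda A(r).
\end{equation}

\emph{Step 3: the variation.} For $0<\varepsilon<a-r$ define the compact sets
\[
Z_\varepsilon=\Gamma\cap\{r\le u\le r+\varepsilon\},\qquad E_\varepsilon=J^+(S)\cap\{\tau^{Z_\varepsilon}\ge r\},
\]
and the Cauchy surfaces
\[
S'=\partial J^-(S\cup E_\varepsilon),\qquad T'=\partial J^-(T\cup Z_\varepsilon).
\]
Let $x\in S'$. Then $x\in J^+(S)$, so $\tau^T(x)\le r$. Also $\tau^{Z_\varepsilon}(x)\le r$, since otherwise $x\in I^-(E_\varepsilon)$. Therefore $(S',T')$ is a slab. It lies in $J^+(S)\cap\{u\le r+\varepsilon\}$, which is inside the prescribed neighbourhood when $\varepsilon$ is small.

We check that it spans $B$. On $\Gamma\cap T$ we have $\tau_B<r$, since equality at one point would give $\tau_B=u$ at a point of $Z$. By compactness, $\tau_B<r$ on $Z_\varepsilon$ for small $\varepsilon$. So $B$ misses $I^-(E_\varepsilon)$, and $B\subset J^+(S')$. The inclusion $B\subset J^-(T')$ is clear.

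Since $J^-(E_\varepsilon)\cap J^+(S)=E_\varepsilon$, we have $v(S')-v(S)=\m(E_\varepsilon)$. Moreover $v(T')-v(T)\ge\m(Z_\varepsilon)$. Maximality now yields
\begin{equation}\label{eq:hall}
\lambda\int_r^{r+\varepsilon}A\,dt=\lambda\,\m(Z_\varepsilon)\le\m(E_\varepsilon).
\end{equation}

\emph{Step 4: the measure of $E_\varepsilon$.} The set $E_\varepsilon$ need not be contained in $\Gamma$, and the needles of $S$ that meet it may be very short. We therefore use a second family of needles. Let $V=\Gamma\cap\{u=a\}$, which is compact and achronal, and put $w=\tau^V$.

Each $z\in Z_\varepsilon$ has $w(z)\ge a-r-\varepsilon$. Moreover, $u+w\le a$ on $J^+(S)\cap J^-(V)$. Hence
\[
a-\varepsilon\le w\le a\qquad\text{on }E_\varepsilon .
\]
Fix $\delta\in(0,a)$. For $\varepsilon<\delta$, consider the compact set
\[
W_\varepsilon=J^+(S)\cap\{w\ge a-\delta\}\cap\{u+w\ge a-\varepsilon\}.
\]
Suppose that a past needle of $V$, with density $k$, meets $E_\varepsilon$. It can do so only at parameters $t\in[a-\varepsilon,a]$. From such a point towards $V$, the needle stays in $J^+(S)$ and $u+w$ does not decrease. So its points with parameter $t'\in[a-\delta,a-\varepsilon]$ belong to $W_\varepsilon$. By \eqref{eq:conc}, $k(t)\le(a/(a-\delta))^nk(t')$. Integrating in $t$, in $t'$ and over the needles, we obtain
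\begin{equation}\label{eq:E}
\frac{\m(E_\varepsilon)}{\varepsilon}\le\Big(\frac a{a-\delta}\Big)^n\,\frac{\m(W_\varepsilon)}{\delta-\varepsilon}.
\end{equation}

As $\varepsilon\to0$, the sets $W_\varepsilon$ decrease to a set on which $u+w=a$ and $u\le\delta$. This set is contained in $\Gamma\cap\{u\le\delta\}$. Thus \eqref{eq:hall} and \eqref{eq:E} give
\[
\lambda A(r)\le\Big(\frac a{a-\delta}\Big)^n\frac1\delta\int_0^\delta A\,dt .
\]
Letting $\delta\to0$ we contradict \eqref{eq:bad}. This proves \eqref{eq:goal}. The last assertion of the theorem follows from Lemma \ref{lem:ray}(a).
\end{proof}

\section{Existence and uniqueness of CMC surfaces}\label{sec:cmc}

We begin with a comparison principle. Sliding replaces the second variation argument of Brill and Flaherty \cite{BF}.

\begin{proposition}\label{prop:comp}
Let $\Sigma,\Sigma'$ be Cauchy surfaces and $L=I^+(\Sigma)\cap I^-(\Sigma')$. Assume that $e^{-ct}h_\alpha$ is non-increasing on almost every future needle of $\Sigma$ that meets $L$, and that $e^{ct}h_\alpha$ is non-increasing on almost every past needle of $\Sigma'$ that meets $L$. If the decrease is strict in one of the two families, then $\Sigma'\preceq\Sigma$.

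In particular, $\Sigma'\preceq\Sigma$ if $c\neq0$ and, away from a compact set $B\subset\Sigma\cap\Sigma'$, the surface $\Sigma$ has $H\le c$ and $\Sigma'$ has $H\ge c$.
\end{proposition}

\begin{proof}
Otherwise we can choose $0<s<\tau(\Sigma,\Sigma')$. The sets $Y=L\cap\{\tau_\Sigma>s\}$ and $Y'=L\cap\{\tau^{\Sigma'}>s\}$ are open, non-empty and relatively compact. The future needles of $\Sigma$ slide $Y$ into $Y'$, and the past needles of $\Sigma'$ sl, in turn, $Y'$ into $Y$. So
\[
\m(Y)\le e^{cs}\m(Y'),\qquad \m(Y')\le e^{-cs}\m(Y).
\]
One of these inequalities is strict, which is absurd.

For the last claim, a needle that meets $L$ has its foot outside $\Sigma\cap\Sigma'$ by achronality. Strictness comes from Lemma \ref{lem:ray}(c).
\end{proof}

\begin{lemma}\label{lem:limit}
Let $r_j\to0$. For each $j$, let $(S_j,T_j)$ be locally maximizing relative to $B$, with parameters $r_j$ and $c$. Assume that all these slabs lie in one compact set. Then, along a subsequence, $S_j$ and $T_j$ converge to the same Cauchy surface. This surface contains $B$ and has $H=c$ away from $B$.
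\end{lemma}

\begin{proof}
By Lemma \ref{lem:cauchy}(c), we may assume that $S_j\to S$ and $T_j\to T$. We have $\tau(S_j,T_j)\le r_j$, and Theorem \ref{thm:key} gives $\tau(T_j,S_j)=0$. So $S=T$, and $B\subset J^+(S)\cap J^-(S)=S$. Theorem \ref{thm:key} and Corollary \ref{cor:closed}, applied to $S_j$, give $H\le c$ away from $B$. Their duals, applied to $T_j$, give $H\ge c$ away from $B$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{thm:main}.}
Uniqueness follows from Proposition \ref{prop:comp}.

\smallskip
(i) Let $\Sigma^+$ have $H\le c$, let $\Sigma^-$ have $H\geq c$, and let $r$ be small. By Proposition \ref{prop:barrier}, replacing a slab $(S,T)$ by
\[
\big((S\vee\Sigma^-_{-r})\wedge\Sigma^+,\ (T\vee\Sigma^-)\wedge\Sigma^+_r\big)
\]
does not decrease $\Phi$. So it suffices to maximize over the slabs with
\[
\Sigma^-_{-r}\wedge\Sigma^+\preceq S\preceq\Sigma^+,\qquad \Sigma^-\wedge\Sigma^+\preceq T\preceq\Sigma^+_r .
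\]
These form a compact family, and they lie in a compact set independent of small $r$. Hence one of them maximizes $\Phi$ among all slabs. Lemma \ref{lem:limit}, with $B=\emptyset$, gives a Cauchy surface $\Sigma$ with $H=c$ and
\begin{equation}\label{eq:between}
\Sigma^-\wedge\Sigma^+\preceq\Sigma\preceq\Sigma^+ .
\end{equation}

(ii) By Lemma \ref{lem:cauchy}(a), the sets $\Sigma^\pm=\partial J^\pm(B)$ are Cauchy surfaces. The slab $(\Sigma^+,\Sigma^+)$ spans $B$. Any slab spanning $B$ has $\tau(S,B)\le r$ and $\tau(B,T)\le r$. Therefore
\[
\Sigma^-_{-r}\preceq S\preceq\Sigma^+,\qquad \Sigma^-\preceq T\preceq\Sigma^+_r .
\]
As before, for small $r$ there is a maximizer among the slabs spanning $B$, and Lemma \ref{lem:limit} applies.

\smallskip
(iii) Let $C^+$ be the set of $c\in\R$ for which some Cauchy surface through $p$ has $H\le c$. Define $C^-$ in the same way with $H\geq c$. All Cauchy surfaces through $p$ lie in the compact set $X\setminus I(p)$. So $C^+$ and $C^-$ are closed, by Corollary \ref{cor:closed}.

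We claim that $C^+\cup C^-=\R$. Given $c$, take the maximizers $(S,T)$ of part (ii) for $B=\{p\}$. Since $\tau_S(p)+\tau^T(p)\le r$, one of the two terms is smaller than $r$. Suppose that $\tau^T(p)<r$ along a sequence $r\to0$. A causal curve from $p$ to $z\in I^+(T)$ meets $T$. So, for every $z\in I^+(T)$,
\[
\tau(p,z)\le\tau^T(p)+\tau_T(z)<r+\tau_T(z)=\tau_S(z).
\]
By Proposition \ref{prop:char}(b), the property $\mathrm M(c,\{p\},r)$ of $S$ is then the same as $\mathrm M(c,\emptyset,r)$. The limit surface thus has $H\le c$, and $c\in C^+$. In the other case, dually, $c\in C^-$.

Fix $y\gg p$. By Lemma \ref{lem:ray}(b), $C^+$ contains no $c<-n/\tau(p,y)$. Hence $C^-\neq\emptyset$, and dually $C^+\neq\emptyset$. Since $\R$ is connected, there is $c\in C^+\cap C^-$. Apply (i) to the two corresponding surfaces through $p$. By \eqref{eq:between}, the resulting CMC surface contains $p$.

It remains to prove the last sentence of (iii), which in the smooth case is due to Tipler \cite{Tip}. The past of a future inextendible causal curve is a terminal indecomposable past set. Every point lies in such a past, by (F2) and (F4). So, if the future causal boundary is one point, all these pasts equal $X$.

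It follows that $J^+(S)\setminus I^+(x)$ is compact for every $x$. Otherwise, (F4) would give a future inextendible causal curve that avoids $I^+(x)$. Now cover $S$ by finitely many sets $I^-(x_i)$. Every $p\in J^+(S)$ outside a compact set lies in all the $I^+(x_i)$. For such $p$ we have $J^-(S)\subset I^-(p)$. Hence $X\setminus I(p)$ is a closed subset of the compact set $J^+(S)\setminus I^+(p)$. \qed

\medskip

We now bring in completeness. A \emph{$\Sigma$-ray} is a timelike realizer $\gamma:[0,\infty)\to X$ with $\gamma(0)\in\Sigma$ and $\tau_\Sigma(\gamma(t))=t$.

\begin{lemma}\label{lem:complete}
Let $X$ be future timelike complete, and let $\Sigma$ be a Cauchy surface. Realizers of $\tau_\Sigma$ that end at a divergent sequence of points subconverge to a $\Sigma$-ray. The function $\tau_\Sigma$ is proper on $J^+(\Sigma)$, so $\Sigma_s$ is a Cauchy surface for all $s>0$. The union of the $\Sigma$-rays is closed.
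\end{lemma}

\begin{proof}
By continuity, the limit curve in (F4) satisfies $\tau(x,z)=\tau_\Sigma(z)-\tau_\Sigma(x)$ for any two of its points $x\le z$. It leaves $\Sigma$, so it has positive length and is timelike. By completeness its length is infinite. Hence $\tau_\Sigma$ is unbounded on the given sequence. Closedness follows by applying (F4) to long initial segments of rays.
\end{proof}

As in \cite{CM2}, we measure area by the Minkowski content
\[
\Area\Sigma=\limsup_{\varepsilon\to0}\varepsilon^{-1}\m(Y_\varepsilon),\qquad Y_\varepsilon=\{0<\tau_\Sigma\le\varepsilon\}.
\]
The set $Y_\varepsilon$ meets any timelike realizer in a set of length at most $\varepsilon$. Apply this to the needles of $\Sigma_{-s}$, and note that $\tau_{\Sigma_{-s}}$ has a positive lower bound on $Y_\varepsilon$. The second bound in \eqref{eq:conc} then shows that $\Area\Sigma<\infty$. If $\Sigma$ has $H\le c$, monotone convergence gives $\Area\Sigma=\int_Qh_\alpha(0)\,d\q$.

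\medskip
\noindent\emph{Proof of Theorem \ref{thm:expanding}.}
Let $S$ have $H\ge c_0$, and let $c\in(0,c_0]$. Then $S$ has $H\geq c$, and $S_{n/c}$ has $H\le c$ by Lemmas \ref{lem:complete} and \ref{lem:ray}. Theorem \ref{thm:main} provides a unique $\Sigma(c)$.

Let $c<c'$ and $s=n/c-n/c'$. By Lemma \ref{lem:ray}(a), $\Sigma(c')_s$ has $H\le c$. Proposition \ref{prop:comp} therefore gives
\[
\Sigma(c')\preceq\Sigma(c)\preceq\Sigma(c')_s .
\]
This proves the monotonicity and the distance bound. Continuity follows from compactness, Corollary \ref{cor:closed} and uniqueness.

Let $p$ lie between $\Sigma(c')$ and $\Sigma(c)$. The two sets $\{b\in[c,c']:p\in J^\pm(\Sigma(b))\}$ are closed and non-empty, and they cover $[c,c']$. So they intersect, and $p$ lies on some $\Sigma(b)$.

Finally, the set $Y_\varepsilon$ of $\Sigma(c)$ is contained in $\{0<\tau_{\Sigma(c')}\le s+\varepsilon\}$. We integrate along the needles of $\Sigma(c')$ and use Lemma \ref{lem:ray}(b):
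\[
\m(Y_\varepsilon)\le\varepsilon\,\big(1+c'(s+\varepsilon)/n\big)^n\Area\Sigma(c').
\]
Since $1+c's/n=c'/c$, the area inequality follows. \qed

\section{The BSC in the absence of horizons}\label{sec:bsc}

In the smooth case, rigidity comes from the strong maximum principle; see for instance \cite{GV}. Here it comes from a volume count and from the fact that the past of a ray is open.

\begin{proposition}\label{prop:half}
Let $X$ be a future timelike complete SEC space, and let $\Sigma$ be a Cauchy surface with $H\le0$. Then every point of $J^+(\Sigma)$ lies on a $\Sigma$-ray, almost every future needle is infinite and has constant density, and $\Sigma$ has $H=0$.
\end{proposition}

\begin{proof}
Put $u=\tau_\Sigma$, and extend each $h_\alpha$ by zero beyond $\ell_\alpha$. Let $\gamma$ be a $\Sigma$-ray, and fix $a,s>0$. For $R>a+s$ define
\[
Y_R=\{u>0,\ \tau(\cdot,\gamma(R))>R-a\},\qquad Y_R'=\{u>s,\ \tau(\cdot,\gamma(R))>R-a-s\}.
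\]
The past needles of the point $\gamma(R)$ slide $Y_R$ into $Y_R'$, with the factor given by \eqref{eq:conc}. Moreover, $\gamma_\alpha(t+s)\in Y_R'$ implies $\gamma_\alpha(t)\in Y_R$. Hence
\[
\Big(1-\frac s{R-a}\Big)^n\m(Y_R)\le\m(Y_R')\le\int_Q\int_0^{\ell_\alpha}1_{Y_R}(\gamma_\alpha(t))\,h_\alpha(t+s)\,dt\,d\q .
\]
As $R\to\infty$, the sets $Y_R$ increase to a set $Y^a\subset\{0<u<a\}$. It has finite measure by Lemma \ref{lem:complete}. In the limit,
\[
\int_Q\int_0^{\ell_\alpha}1_{Y^a}(\gamma_\alpha(t))\,\big(h_\alpha(t)-h_\alpha(t+s)\big)\,dt\,d\q\le0 .
\]
The integrand is non-negative, so it vanishes almost everywhere. The sets $Y^a$ exhaust $I^+(\Sigma)\cap I^-(\gamma)$, and $s$ is arbitrary. Thus almost every point of $I^+(\Sigma)\cap I^-(\gamma)$ lies on an infinite needle. On such a needle $h_\alpha^{1/n}$ is positive, concave and non-increasing, and hence constant.

Let $W$ be the union of the $\Sigma$-rays. It is closed, so it contains $J^+(\Sigma)\cap I^-(\gamma)$ for every $\Sigma$-ray $\gamma$. Since $\gamma\subset I^-(\gamma)$, the set $W$ is also open in $J^+(\Sigma)$. So the closed set $F=J^+(\Sigma)\setminus W$ contains every curve in $J^+(\Sigma)$ that meets it.

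Suppose that $x\in F$. Then the non-compact set $J^+(x)$ lies in $F$. Realizers of $u$ that end at a divergent sequence in $J^+(x)$ also lie in $F$, and they subconverge to a $\Sigma$-ray in $F$. This is absurd, so $W=J^+(\Sigma)$. Countably many sets $I^-(\gamma)$ therefore cover $J^+(\Sigma)$, which proves the claim about needles.

Finally, a $\Sigma$-ray starts at every point of $\Sigma$. Hence $\Sigma=(\Sigma_R)_{-R}$ for all $R>0$. By the dual of Lemma \ref{lem:ray}(a), $\Sigma$ has $H\ge-n/R$. Let $R\to\infty$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{thm:split}.}
By Proposition \ref{prop:half} or its dual, $\Sigma$ has $H=0$, and so both versions apply. The signed distance $\theta=\tau_\Sigma-\tau^\Sigma$ is proper, and $\theta(z)-\theta(x)\ge\tau(x,z)$ whenever $x\le z$.

Call a causal curve \emph{calibrated} if equality holds along it. Calibrated curves are realizers, and their concatenations are calibrated. At each $y\in\Sigma$, a past and a future $\Sigma$-ray join to form a calibrated line $f(y,\cdot)$ with $\theta(f(y,t))=t$. Any $\Sigma$-ray can be used here, so every point of $X$ lies on a calibrated line.

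A calibrated segment can be prolonged backwards by the calibrated line through its initial point. By (F3) and non-branching, the segment is then contained in that line. Thus each point lies on exactly one calibrated line, and $f$ is a bijection.

Let $(y_j,t_j)\to(y,t)$. The points $f(y_j,t_j)$ stay in a compact set. Any accumulation point $x$ has $\theta(x)=t$, and it either equals $y$ or is joined to $y$ by a calibrated segment. So $x=f(y,t)$. Hence $f$ is continuous. It is also proper, and therefore a homeomorphism.

For $R>0$, the surface $\Sigma_{-R}$ has $H\geq0$ by the dual of Lemma \ref{lem:ray}(a). By the dual of Proposition \ref{prop:half}, it has $H=0$. On its future we have $\tau_{\Sigma_{-R}}=\theta+R$, so its future needles lie on the calibrated lines. By Proposition \ref{prop:half}, almost all of them are infinite and have constant density. Now \eqref{eq:dis} shows that $\m$ has the form $f_\#(\mu\otimes dt)$ on $\{\theta>-R\}$. The measure $\mu(E)=\m(f(E\times(0,1)))$ is finite and independent of $R$.

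The last assertions follow from Theorem \ref{thm:main}(iii), since a CMC surface has $H\le0$ or $H\geq0$. \qed

\section{Smooth spacetimes}\label{sec:smooth}

For the regularity statement we use the prescribed mean curvature theorem of Gerhardt \cite[Theorem 6.1]{Ger}; see also \cite[Theorem 4.1]{Bart84}.

\begin{theorem}\label{thm:ger}
Let $S^+\subset I^+(S^-)$ be smooth, compact, spacelike Cauchy surfaces of a smooth spacetime, and let $F$ be a smooth function. If $H<F$ on $S^+$ and $H>F$ on $S^-$, then there is a smooth spacelike Cauchy surface between them on which $H=F$.
\end{theorem}

\noindent\emph{Proof of Theorem \ref{thm:smooth}.}
(i) We saw in Section \ref{sec:prelim} that smooth CMC surfaces satisfy our definition. Conversely, let $\Sigma$ have $H=c$ in our sense. Choose smooth spacelike Cauchy surfaces $S^\pm\subset I^\pm(\Sigma)$, and smooth functions $F_\pm\ge0$ that are positive exactly on $I^\pm(\Sigma)$. For large $\Lambda$, Theorem \ref{thm:ger} applies to $F=c+\Lambda(F_+-F_-)$. It gives a smooth spacelike Cauchy surface $\Sigma'$ with $H=F$.

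A past needle of $\Sigma'$ that meets $I^+(\Sigma)$ has its foot in $I^+(\Sigma)$, where $F>c$. On such a needle, $e^{ct}h_\alpha$ is strictly decreasing. Proposition \ref{prop:comp} gives $\Sigma'\preceq\Sigma$, and its dual gives $\Sigma\preceq\Sigma'$. So $\Sigma=\Sigma'$.

\smallskip
(ii) Take Gaussian coordinates on a small collar $M_0=(-2\delta,2\delta)\times\Sigma$, and write the volume form of $g$ as $h(t,x)\,dt\,dx$. Since $c\neq0$, the Raychaudhuri equation shows that $e^{-ct}h(t,x)$ is strictly increasing for $t\le0$ and strictly decreasing for $t\ge0$.

For large $j$, both $dt$ and $\partial_t$ are timelike for $g_j$. Then $(M_0,g_j)$ is globally hyperbolic, and so it is an SEC space. Its Cauchy surfaces are uniformly Lipschitz graphs over $\Sigma$. Fix $r<\delta/2$. Let $(S_j,T_j)$ maximize the weighted volume of $g_j$ among the $g_j$-slabs contained in $\{|t|\le\delta\}$.

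Consider any subsequence along which $S_j$ and $T_j$ converge uniformly, to the graphs of $\varphi$ and $\psi$. The lengths of vertical segments converge, so $\psi\le\varphi+r$. For $0<r'<r$ and large $j$, the pair $(\{t=0\},\{t=r'\})$ is a $g_j$-slab, because $g_j\ge-(1+o(1))\,dt^2$. Hence $(S_j\wedge\{t=0\},\,T_j\wedge\{t=r'\})$ is a competitor. We compare it with the maximizer, and let $j\to\infty$ and then $r'\to r$. With $\varphi^+=\max(\varphi,0)$, we obtain
\[
0\le\int_\Sigma\Big(e^{-cr}\int_r^{\max(\psi,r)}h\,dt-\int_0^{\varphi^+}h\,dt\Big)dx
\le\int_\Sigma\int_0^{\varphi^+}\big(e^{-cr}h(t+r,x)-h(t,x)\big)\,dt\,dx .
\]
The last integrand is negative, so $\varphi\le0$. Dually, $\psi\ge0$. Together with $\psi\le\varphi+r$, this gives $|\varphi|,|\psi|\le r$.

Thus $S_j$ and $T_j$ lie in $\{|t|<2r\}$ for all large $j$, and the slab is locally maximizing. By Theorem \ref{thm:key}, $T_j$ has $H\le c$ and $S_j$ has $H\geq c$ for $g_j$. Theorem \ref{thm:main} gives a surface $\Sigma_j$ with $H=c$ between them. It is smooth and spacelike by (i). It is unique in $M_0$, so it does not depend on $r$. As $r$ is arbitrarily small, $\Sigma_j\to\Sigma$ uniformly. \qed

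\end{document}
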